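\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Zjs}{\mathcal{Z}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Strict comparison and selflessness of simple C$^*$-algebras\\
with arbitrary trace simplex}
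\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a unital separable simple infinite-dimensional C$^*$-algebra with a tracial state has strict comparison if and only if its norm ultrapower contains a free semicircular system over it, with operator-valued covariance. Nuclearity is not assumed, and the trace simplex is arbitrary. It follows that the minimal tensor product of such an algebra with any exact C$^*$-algebra is pure. The main step is a form of Popa's free independence theorem which holds uniformly over all traces.
\end{abstract}

\section{Introduction}\label{Sec1}

A simple C$^*$-algebra has strict comparison when its traces decide the Cuntz order on its positive elements. A. S. Toms and W. Winter predicted that, for nuclear algebras, this condition is the same as absorption of the Jiang--Su algebra $\Zjs$. One direction is due to M. R\o rdam \cite{Ror}. H. Matui and Y. Sato obtained the other for algebras with finitely many extremal traces \cite{MS}. Their restriction on traces was weakened in \cite{KR,Sat,TWW} and traded for uniform property $\Gamma$ in \cite{CETW}. It was removed in 2026 by OpenAI \cite{OAI}, and by S. Evington, S. Hua, C. Schafhauser, A. Seth, A. Tikuisis and S. White \cite{EHSSTW} in combination with a theorem of H. Thiel \cite{Thi}.

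Without nuclearity, $\Zjs$-absorption is too much to ask: the reduced C$^*$-algebras of free groups have strict comparison \cite{AGKP} but do not absorb $\Zjs$. A substitute is L. Robert's notion of selflessness \cite{Rob25}, in which the ultrapower contains elements that are free from the algebra, rather than elements that commute with it. Robert has recently proved that a unital simple infinite-dimensional C$^*$-algebra with a unique trace is selfless if and only if it has strict comparison \cite{Rob26}. This is the non-nuclear counterpart of the theorem of Matui and Sato for one trace. A selfless algebra cannot have two tracial states, so that in general one has to allow operator-valued freeness. Such notions were introduced by D. Gao, M. Junge, S. Kunnawalkam Elayavalli, G. Patchell and Robert \cite{GJKPR}. M. Gould and Robert \cite{GR} showed that a simple C$^*$-algebra with a weakly selfless completely positive map is pure, and derived pureness of tensor products from hypotheses of this kind.

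In this paper we go in the opposite direction, from strict comparison to operator-valued freeness, with no assumption on the trace simplex. The result may be regarded as a Toms--Winter theorem without nuclearity.

\begin{theorem}\label{ThmMain}
Let $A$ be a unital separable simple infinite-dimensional C$^*$-algebra with $T(A)\neq\emptyset$. The following conditions are equivalent.
\begin{enumerate}
\item $A$ is locally selfless.
\item $A$ has strict comparison.
\item For every exact C$^*$-algebra $B$, the minimal tensor product $A\otimes B$ has strict comparison by traces and is pure.
\end{enumerate}
\end{theorem}

Let us explain the terms. For a unital C$^*$-algebra $E$ and a unital completely positive (u.c.p.) map $\eta:E\to E$, let $\cT(E,\eta)$ be the universal unital C$^*$-algebra generated by a unital copy of $E$ and elements $\ell_1,\ell_2,\dots$ with
\begin{equation}\label{Toeplitz}
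\ell_i^*a\ell_j=\delta_{i,j}\eta(a),\quad a\in E.
\end{equation}
The elements $s_i=\ell_i+\ell_i^*$ form the free semicircular system over $E$ with covariance $\eta$ \cite{Shl}. We put $S(E,\eta)=C^*(E,s_1,s_2,\dots)$. We call $A$ \emph{locally selfless} if there are a C$^*$-algebra $E$ containing $A$ unitally, a u.c.p.\ map $\eta:E\to E$, and a homomorphism from $S(E,\eta)$ to the norm ultrapower $A^\omega$ which extends the diagonal embedding of $A$. Robert's notion corresponds to $E=A$ and $\eta=\tau(\cdot)1$. The notion differs from those of \cite{GJKPR,GR} in that the covariance may live on a larger algebra than $A$.

We write $T(A)$ for the set of tracial states, $\precsim$ for Cuntz subequivalence, $[a]$ for the Cuntz class of $a$, and $d_\tau(a)=\lim_n\tau(a^{1/n})$. \emph{Strict comparison} for $A$ means that $a\precsim b$ whenever $a,b\in(A\otimes\K)_+$ satisfy $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(A)$. A general C$^*$-algebra $C$ has \emph{strict comparison by traces} if $a\precsim b$ whenever $a,b\in(C\otimes\K)_+$ and, for some $\gamma<1$, $d_\tau(a)\leq\gamma d_\tau(b)$ for all lower semicontinuous $[0,\infty]$-valued traces $\tau$. For $A$ as in the theorem the two conditions agree, by the usual compactness argument on $T(A)$. The algebra $C$ is \emph{almost divisible} if for $a\in(C\otimes\K)_+$, $\ep>0$ and $k\in\N$ there is $z$ with $k[z]\leq[a]$ and $[(a-\ep)_+]\leq(k+1)[z]$. It is \emph{pure} \cite{Win} if it is almost divisible and its Cuntz semigroup is almost unperforated.

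It is trivial that $\Zjs$-absorption passes to tensor products. For pureness this is far from clear, and even the case of $C(X)\otimes A$ was settled only recently, by A. Seth and E. Vilalta \cite{SV}. We obtain the following.

\begin{corollary}\label{CorPure}
Let $A$ be a unital separable simple pure C$^*$-algebra all of whose $2$-quasitraces are traces, for instance an exact one. Then $A\otimes B$ is pure for every exact C$^*$-algebra $B$.
\end{corollary}

For a unique trace, Theorem \ref{ThmMain} is covered by \cite{Rob26,GR}. The new implication is (ii)$\Rightarrow$(i) for arbitrary $T(A)$, and with it (ii)$\Rightarrow$(iii). The implication (i)$\Rightarrow$(iii) is close to \cite{GR}; we prove it in Section \ref{Sec5} because our hypothesis is different. We do not know whether one can always take $E=A$, and we do not treat non-unital or non-simple $A$.

The proof of (ii)$\Rightarrow$(i) has two ingredients. The first is a version of S. Popa's theorem on free independence in ultrapowers of II$_1$ factors \cite{Pop} which is uniform over $T(A)$ (Theorem \ref{ThmPopa}). In the nuclear theory, solutions for individual traces are glued together by approximately central projections. These are not available here, since the factors $\pi_\tau(A)''$ may fail property $\Gamma$. We work instead over a non-central commutative algebra, and obtain the semicircular elements from a central limit argument in which every increment is chosen for all traces at once. The use of small increments is inspired by Popa's incremental patching.

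The second ingredient is a variant of the excision in small central sequences of Matui and Sato \cite[Proposition 2.2]{MS}. The states that we have to excise are seen by only some of the traces. We therefore split a small central element into central pieces, each of which is small relative to the place where it is to be sent (Proposition \ref{PropExcision}). With this we correct the tracial solution to a solution in norm. For one trace, strict comparison is used in the ultrapower for the same purpose in \cite{Rob26}. Checking norm estimates through the universal property \eqref{Toeplitz} is an idea which we take from N. Ozawa \cite{Oza}.

We close with some notation. Fix a free ultrafilter $\omega$ on $\N$. Let $T_\omega$ be the set of limit traces $(a_n)_n\mapsto\lim_\omega\tau_n(a_n)$ on $A^\omega$, where $\tau_n\in T(A)$. Put $\|x\|_{p,\tau}=\tau(|x|^p)^{1/p}$, $\|x\|_2=\sup_{\tau\in T_\omega}\|x\|_{2,\tau}$, and
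\[
J=\{x\in A^\omega\mid\|x\|_2=0\},\qquad M=A^\omega/J.
\]
The quotient map is denoted by $q$. The limit traces form a faithful family of traces on $M$. We use E. Kirchberg's $\ep$-test \cite[Lemma 3.1]{KR}: countably many conditions of the form $\lim_\omega f_n(x_n)=0$, with $f_n\geq0$, can be met simultaneously as soon as every finite subfamily can be met approximately. We also use that $J$ is a $\sigma$-ideal \cite[Proposition 4.6]{KR}: for each separable C$^*$-subalgebra $Y\subset A^\omega$ there is a positive contraction $e\in J\cap Y'$ with $ey=y$ for all $y\in J\cap Y$. In Sections \ref{Sec2}--\ref{Sec4}, $A$ is as in Theorem \ref{ThmMain}.

\section{Free semicircular systems in the tracial ultrapower}\label{Sec2}

The algebra $\cT(E,\eta)$ is the Toeplitz--Pimsner algebra of the correspondence $(E\otimes_\eta E)^{\oplus\infty}$, and it acts faithfully on the associated Fock module $\cF$ \cite{Pim,FR}. Let $\Omega\in\cF$ be the vacuum vector and let $\E_0(b)=\langle\Omega,b\Omega\rangle$ be the vacuum expectation onto $E$. We have $\ell_i^*a\Omega=0$ for $a\in E$, and $S(E,\eta)\Omega$ is dense in $\cF$. Each $s_i$ has the semicircle distribution $\mu$ on $[-2,2]$. The aim of this section is the following theorem, in which strict comparison is not assumed.

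\begin{theorem}\label{ThmPopa}
Suppose that $M$ has real rank zero. Then every separable subset of $M$ lies in a separable unital C$^*$-subalgebra $E\subset M$ with the following properties.
\begin{enumerate}
\item There is a conditional expectation $\E$ from $E$ onto a unital commutative subalgebra $D$, generated by projections, such that $\tau\circ\E=\tau$ for all $\tau\in T_\omega$.
\item There is an injective homomorphism $\theta:S(E,\E)\to M$ which is the identity on $E$ and satisfies $\tau\circ\theta=\tau\circ\E_0$ for all $\tau\in T_\omega$.
\end{enumerate}
\end{theorem}

We prepare three lemmas, assuming throughout that $M$ has real rank zero.

\begin{lemma}\label{LemHalf}
Every projection $p\in M$ is a sum of two equivalent projections.
\end{lemma}
\begin{proof}
Let $n\in\N$. By Glimm's lemma there is a non-zero $z\in A_+$ with $n[z]\leq[1]$. It is full in $M$, so by real rank zero its hereditary subalgebra in $M$ contains a full projection $f$. We have $\tau(f)\leq1/n$ for all $\tau\in T_\omega$. The Murray--von Neumann semigroup of $M$ has refinement \cite{Zha,AP}, so $[p]$ is a finite sum of classes dominated by $[f]$.

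If $u+u'=[f]=y+y'$, refinement gives $u=\alpha+\beta$, $y=\alpha+\gamma$ with $\alpha+\beta+\gamma\leq[f]$. Hence $u+y=2\alpha+(\beta+\gamma)$ with $\beta+\gamma\leq[f]$. By induction, $[p]=2x+y$ for some $x$ and some $y\leq[f]$. Thus there is a partial isometry $w$ with $w^2=0$ and $\|w^*w+ww^*-p\|_2\leq n^{-1/2}$. The $\ep$-test yields $w\in M$ with $w^2=0$ and $w^*w+ww^*=p$, and then $w^*w$ and $ww^*$ are the required projections.
\end{proof}

\begin{lemma}\label{LemPaving}
Every separable subset of $M$ lies in a separable unital C$^*$-subalgebra $E\subset M$ containing
\begin{itemize}
\item finite partitions of unity $P_1,P_2,\dots$ by non-zero projections, each refining the preceding one, which generate a commutative algebra $D$, and
\item a unital copy $U$ of $\bigotimes_{l=1}^\infty M_2$ commuting with $D$,
\end{itemize}
such that for every $y\in E$ the elements $\Phi_k(y)=\sum_{p\in P_k}pyp$ converge in norm to an element $\Phi(y)$ of $C^*(D,U)\cong D\otimes U$.
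\end{lemma}
\begin{proof}
Suppose that a partition $P_k$ and a unital copy $U_k$ of $M_{2^k}$ commuting with it have been chosen. Let $F_k\subset M$ be finite. Write $M=U_k\otimes M_k'$, where $M_k'=M\cap U_k'$ is isomorphic to a corner of $M$.

Given a self-adjoint $y\in M_k'$, approximate each $pyp$, $p\in P_k$, by a self-adjoint element of $pM_k'p$ with finite spectrum. The spectral projections of these elements refine $P_k$, and each of them compresses $y$ approximately to a scalar. This property survives further refinement. Treating in turn the real and imaginary parts of the matrix entries of the elements of $F_k$, we get a refinement $P_{k+1}\subset M_k'$ such that $\Phi_{k+1}(y)$ is within $1/k$ of $C^*(P_{k+1},U_k)$ for all $y\in F_k$. Halving each $p\in P_{k+1}$ in $M_k'$ by Lemma \ref{LemHalf}, we find a unital copy of $M_2$ commuting with $U_k$ and $P_{k+1}$. Set $U_{k+1}=U_k\otimes M_2$.

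Let $E$ be generated by the given set and all the $P_k$ and $U_k$. By bookkeeping, we may choose the $F_k$ to be increasing with union dense in $E$. We have $\Phi_l\Phi_k=\Phi_l$ for $l\geq k$, and $\Phi_l$ fixes $D\otimes U$. So if $\Phi_k(y)$ is within $\ep$ of $D\otimes U$, then $\|\Phi_l(y)-\Phi_k(y)\|\leq2\ep$ for all $l\geq k$. The convergence follows.
\end{proof}

Fix $E$, $D$, $U$ and $\Phi$ as in the lemma, and let $U_n\subset U$ be the product of the first $n$ factors. Then $\E=(\id\otimes\tr)\circ\Phi$ is a conditional expectation from $E$ onto $D$. It preserves every tracial state of $E$, because $\Phi$ does and $U$ has a unique trace.

\begin{lemma}\label{LemIncrement}
For every finite set $F\subset E$ and $\ep>0$, there is a self-adjoint unitary $x\in D\otimes U$ such that, for all $y,y'\in F$ and $\tau\in T_\omega$,
\begin{align}
\|\E(yxy')\|_{2,\tau}&<\ep,\label{Inc1}\\
|\tau(xyxy')-\tau(\E(y)\E(y'))|&<\ep.\label{Inc2}
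\end{align}
\end{lemma}
\begin{proof}
We may assume that $F$ consists of contractions. Let $0<\delta<1$ and $r\in\N$. Choose $k$, $n$ and $y_p\in U_n$ with $\|pyp-y_pp\|<\delta$ for all $y\in F$ and $p\in P_k$. Then
\begin{equation}\label{Eapprox}
\Bigl\|\E(y)-\sum_{p\in P_k}\tr(y_p)p\Bigr\|<\delta.
\end{equation}
Let $f\in U_{2n}=U_n\otimes U_n$ be the flip, so that $\tr(fufu')=\tr(u)\tr(u')$ for $u,u'\in U_n$. Take anticommuting self-adjoint unitaries $\gamma_1,\dots,\gamma_r$ in $U_m\cap U_{2n}'$ for some large $m$. Let $\sigma_l$ be $\diag(1,-1)$ in the $l$-th factor of $U$. For each $w\in E$ we have $\E(\sigma_lw)=(\id\otimes\tr)(\sigma_l\Phi(w))\to0$ in norm, and hence
\begin{equation}\label{WeakNull}
\lim_{l\to\infty}\sup_{\tau\in T_\omega}|\tau(\sigma_lw)|=0.
\end{equation}

For $\beta=(p,\alpha)\in P_k\times\{1,\dots,r\}$ and integers $l(\beta)>m$ to be chosen, put
\[
x_\beta=r^{-1/2}pf\gamma_\alpha\sigma_{l(\beta)},\qquad x=\sum_\beta x_\beta.
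\]
For fixed $p$ the elements $\gamma_\alpha\sigma_{l(p,\alpha)}$ anticommute, so $x$ is a self-adjoint unitary. Order the indices $\beta$ and choose the $l(\beta)$ one after another. For $\beta\neq\beta'$, each of the numbers
\[
\tau(x_\beta yx_{\beta'}y'),\qquad\tau\bigl(\E(yx_\beta y')^*\E(yx_{\beta'}y')\bigr)
\]
is, up to complex conjugation, of the form $\tau(\sigma_lw)$, where $l$ is the later of the two choices and $w$ is determined before it. By \eqref{WeakNull} we can arrange that the moduli of all these numbers add up to less than $\delta$, for all $y,y'\in F$ and all $\tau$. Only the terms with $\beta=\beta'$ remain.

Since $x_\beta=px_\beta p$, the number $\tau(x_\beta yx_\beta y')$ is within $3\delta r^{-1}\tau(p)$ of
\[
\tau(x_\beta y_px_\beta y'_p)=r^{-1}\tau(p)\tr(fy_pfy'_p)=r^{-1}\tau(p)\tr(y_p)\tr(y'_p).
\]
Summing over $\beta$ and using \eqref{Eapprox}, we see that the left side of \eqref{Inc2} is at most $7\delta$.

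Next let $\varphi=\xi\circ\E$, where $\xi$ is a character of $D$. Anticommutation gives $\|\sum_\alpha t_\alpha\gamma_\alpha\sigma_{l(p,\alpha)}\|\leq\sqrt2\|t\|_{\ell^2}$ for $t\in\C^r$. By the Cauchy--Schwarz inequality,
\[
\Bigl|\sum_\alpha t_\alpha\varphi(yx_{(p,\alpha)}y')\Bigr|\leq(2/r)^{1/2}\|t\|_{\ell^2}\,\varphi(ypy^*)^{1/2}.
\]
Thus $\sum_\alpha|\varphi(yx_{(p,\alpha)}y')|^2\leq(2/r)\varphi(ypy^*)$. Summing over $p$ and letting $\xi$ vary, we get $\sum_\beta|\E(yx_\beta y')|^2\leq2/r$ in $D$. Therefore $\|\E(yxy')\|_{2,\tau}^2\leq2/r+\delta$. It remains to take $r$ large and $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmPopa}]
Only (ii) is left. Put $S=S(E,\E)$ and $\E_S=\E\circ\E_0:S\to D$. Choose a countable dense unital $*$-subring $E_1\subset E$ with $\E(E_1)\subset E_1$. A \emph{monomial} of degree $r$ is a formal expression $W=a_0t_{i_1}a_1\cdots t_{i_r}a_r$ with $a_j\in E_1$. Fix an enumeration of the monomials. For $v\in[0,1]^\N$ set
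\[
m_v(W)=\E_S\bigl(W(v_1^{1/2}s_1,v_2^{1/2}s_2,\dots)\bigr)\in D,
\]
and extend $m_v$ linearly. By \eqref{Toeplitz}, $m_v(W)$ is a sum over the non-crossing pairings of equal variables in $W$, where a pair $t_iyt_i$ is evaluated as $v_i\E(y)$. So it is a polynomial in $v$ with coefficients in $E_1\cap D$. Differentiation marks one pair, whence
\begin{equation}\label{Wick}
\frac{\partial}{\partial v_i}m_v(W)=\sum_{W=W_1t_iW_2t_iW_3}m_v\bigl(W_1m_v(W_2)W_3\bigr).
\end{equation}

Fix $N\in\N$ and put $h=N^{-1/2}$. We define sequences $X^k=(X^k_i)_i$ of self-adjoint elements of $E$, and $v^k\in[0,1]^\N$, for $0\leq k\leq N^2$, starting from $X^0=0$ and $v^0=0$. Write
\[
G_k(W)=\E(W(X^k))-m_{v^k}(W)\in D.
\]
In the step from $k$ to $k+1$ only the coordinate $i=\lfloor k/N\rfloor+1$ changes:
\[
X_i^{k+1}=X_i^k+hx_k,\qquad v_i^{k+1}=v_i^k+h^2.
\]
Here $x_k$ is given by Lemma \ref{LemIncrement} with $\ep=h^2$ and with the following finite set $F$. It contains $(X_i^k)^n$ for $0\leq n\leq2N$. For each of the first $N$ monomials $W$ and each decomposition $W=W_1t_iW_2$, it contains $W_1(X^k)$ and $W_2(X^k)$. For each decomposition $W=W_1t_iW_2t_iW_3$ of such a monomial, it contains $W_2(X^k)$ and $W_3(X^k)G_k(W)^*W_1(X^k)$.

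Below, $C$ stands for constants which may depend on the monomial or exponent under discussion, but not on $N$, $k$ or $\tau\in T_\omega$, and $N$ is taken large. By \eqref{Inc1} and H\"older's inequality,
\[
\tau\bigl((X_i^{k+1})^{2p}\bigr)\leq\tau\bigl((X_i^k)^{2p}\bigr)+2ph^3+Ch^2\bigl(1+\tau((X_i^k)^{2p})\bigr).
\]
Each coordinate changes at most $N=h^{-2}$ times, so $\tau((X_i^k)^{2p})\leq C$. As $\E$ is contractive for $\|\cdot\|_{p,\tau}$, we get
\begin{equation}\label{Moments}
\|W(X^k)\|_{p,\tau}\leq C,\qquad\|G_k(W)\|_{p,\tau}\leq C.
\end{equation}

We claim that $g_N(W)=\max_k\|G_k(W)\|_2$ tends to $0$ as $N\to\infty$. This is trivial in degree $0$, and we argue by induction on the degree. Consider one step, and abbreviate $x=x_k$, $v=v^k$, $G=G_k(W)$ and $\overline W_j=W_j(X^k)$. Expand $W(X^{k+1})$ in powers of $h$. The terms $h\E(\overline W_1x\overline W_2)$ are $O(h^3)$ in $\|\cdot\|_{2,\tau}$ by \eqref{Inc1}. So are the terms of order at least three, by \eqref{Moments}. Together with \eqref{Wick}, this gives
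\begin{equation}\label{Step}
G_{k+1}(W)-G=h^2\sum_{W=W_1t_iW_2t_iW_3}
\Bigl(\E(\overline W_1x\overline W_2x\overline W_3)-m_v(W_1m_v(W_2)W_3)\Bigr)+R_k
\end{equation}
with $\|R_k\|_{2,\tau}\leq Ch^3$. In particular $\|G_{k+1}(W)-G\|_{2,\tau}\leq Ch^2$.

By \eqref{Inc2}, the number
\[
\tau\bigl(G^*\E(\overline W_1x\overline W_2x\overline W_3)\bigr)=\tau(x\overline W_2x\overline W_3G^*\overline W_1)
\]
is within $h^2$ of $\tau(G^*\overline W_1\E(\overline W_2)\overline W_3)$. Substitute $\E(\overline W_2)=G_k(W_2)+m_v(W_2)$. We find that a summand of \eqref{Step}, multiplied by $G^*$, has trace within $h^2$ of
\[
\tau\bigl(G^*\overline W_1G_k(W_2)\overline W_3\bigr)+\tau\bigl(G^*G_k(W_1m_v(W_2)W_3)\bigr).
\]
By \eqref{Moments}, the first term has modulus at most $Cg_N(W_2)$. The second has modulus at most $C\sum_dg_N(W_1dW_3)$, where $d$ runs over the coefficients of the polynomial $m_v(W_2)$. Hence there is a finite set $\mathcal W$ of monomials of lower degree, depending only on $W$, such that
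\[
\|G_{k+1}(W)\|_{2,\tau}^2\leq\|G_k(W)\|_{2,\tau}^2+Ch^2\Bigl(h+\sum_{W'\in\mathcal W}g_N(W')\Bigr).
\]
Now $G_0(W)=0$, and at most $Ch^{-2}$ steps affect the variables of $W$. So $g_N(W)^2\leq C(h+\sum_{W'}g_N(W'))\to0$, which proves the claim.

Let $X=X^{N^2}$. We have shown that, for each monomial $W$,
\begin{equation}\label{Limit}
\lim_{N\to\infty}\sup_{\tau\in T_\omega}\bigl|\tau(W(X))-\tau(\E_0(W(s)))\bigr|=0.
\end{equation}
Let $f(t)=\max\{-3,\min\{t,3\}\}$. Since $|t-f(t)|^{2p}\leq9^{-n}t^{2p+2n}$, it follows from \eqref{Limit} that
\[
\limsup_N\sup_\tau\|X_i-f(X_i)\|_{2p,\tau}^{2p}\leq4^p(4/9)^n
\]
for every $n$. Thus \eqref{Limit} remains true with the bounded elements $f(X_i)$ in place of $X_i$. The $\ep$-test now gives self-adjoint $s_i'\in M$ such that $\tau(P(s'))=\tau(\E_0(P(s)))$ for all $\tau\in T_\omega$ and all polynomials $P$ with coefficients in $E$.

The limit traces form a faithful family on $M$, so
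\[
\|P(s')\|=\sup_{\tau\in T_\omega}\lim_{n\to\infty}\tau\bigl(|P(s')|^{2n}\bigr)^{1/2n}\leq\|P(s)\|.
\]
Hence $s_i\mapsto s_i'$ defines the homomorphism $\theta$. If $\theta(b)=0$, then $\E_0(c^*b^*bc)$ is killed by all limit traces for every $c\in S$, so that $bc\Omega=0$. As $S\Omega$ is dense in $\cF$, we get $b=0$.
\end{proof}

\section{Excision with central coefficients}\label{Sec3}

In this section we assume that $A$ has strict comparison. Then $A$ is almost divisible by Thiel's theorem \cite[Corollary 2.5]{Thi} (see also Proposition \ref{PropDiv}). A separable simple finite pure C$^*$-algebra has stable rank one, by a theorem of H. Lin \cite{Lin}. For a separable simple C$^*$-algebra of stable rank one, the quotient of $\ell^\infty(\N,A)$ by the trace-kernel ideal has real rank zero, by work of X. Fu and Lin \cite{FL,Fu}. Hence its quotient $M$ has real rank zero, and Theorem \ref{ThmPopa} applies.

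Fix $E\supset q(A)$, $D$ and $\E$ as in that theorem. We regard $S=S(E,\E)$ as a subalgebra of $M$, and write $\E_S=\E\circ\E_0$ as before.

\begin{proposition}\label{PropExcision}
Let $Y\subset A^\omega$ be a separable unital C$^*$-subalgebra with $q(Y)=S$, and let $e\in J\cap Y\cap Y'$ be a positive contraction. There exist $v_1,v_2,\dots\in J$ and a completely positive map $\chi:D\to J\cap Y'$ with commutative range such that $\chi(1)=e$ and
\[
v_i^*yv_j=\delta_{i,j}\chi(\E_S(q(y))),\quad y\in Y.
\]
\end{proposition}

The first of the two lemmas that we need excises $\E_S$ inside $S$. The second is the only place in this section where comparison is applied directly.

\begin{lemma}\label{LemFree}
For every finite set $F\subset S$ and $\ep>0$, there is a positive contraction $h\in S\cap D'$ such that $\|h(b-\E_S(b))h\|<\ep$ for $b\in F$ and $\inf_{\tau\in T_\omega}\tau((h^2-3/4)_+)>0$.
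\end{lemma}
\begin{proof}
Since $\E$ is a $D$-bimodule map, \eqref{Toeplitz} gives $|d\ell_i-\ell_id|^2=0$ for $d\in D$. So the $s_i$ commute with $D$. We may assume $F\subset C^*(E,s_1,\dots,s_{n-1})$. Every element $b$ of this algebra is approximated by sums of words in which all creation operators stand to the left of all annihilation operators. Therefore $\ell_n^*b\ell_n=\E_S(b)$.

Put $b_0=b-\E_S(b)$ and $Q=1-\ell_n\ell_n^*$. Then $\ell_n^*b_0\ell_n=0$, so $b_0=Qb_0+(1-Q)b_0Q$. For $h=g(s_n)$, where $g:[-2,2]\to[0,1]$ is continuous, we have $Qh^2Q=(\int g^2\,d\mu)Q$. It follows that
\[
\|hb_0h\|\leq2\|b_0\|\Bigl(\int g^2\,d\mu\Bigr)^{1/2}.
\]
Take $g$ with $g(0)=1$ and small support. The number $\tau((h^2-3/4)_+)=\int(g^2-3/4)_+\,d\mu$ is positive and does not depend on $\tau$.
\end{proof}

\begin{lemma}\label{LemSplit}
Let $u_1,\dots,u_r\in A^\omega$ be positive contractions with
\[
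\inf_{\tau\in T_\omega}\sum_{k=1}^r\tau((u_k-3/4)_+)>0.
\]
Let $Y\subset A^\omega$ be separable, $e\in J_+\cap Y'$ and $m\in\N$. Then there are commuting positive elements $\chi_1,\dots,\chi_r\in J\cap Y'$ with sum $e$, and elements $z_{i,k}\in A^\omega$, $1\leq i\leq m$, $1\leq k\leq r$, such that
\[
z_{i,k}^*u_kz_{j,k}=\delta_{i,j}\chi_k,\qquad z_{i,k}^*z_{i,k}\leq2\chi_k.
\]
\end{lemma}
\begin{proof}
Represent $u_k$ by positive contractions $u_{k,n}$ and put $b_{k,n}=(u_{k,n}-1/2)_+$. Let $I_k$ be the set of those $y\in A^\omega$ which have a representative $(y_n)_n$ such that, for every $L\in\N$, the condition
\begin{equation}\label{Small}
L\,d_\tau(|y_n|)\leq d_\tau(b_{k,n})\quad\text{for all }\tau\in T(A)
\end{equation}
holds for $\omega$-almost all $n$. This is a self-adjoint ideal of $A^\omega$, contained in $J$. It has an approximate unit of positive contractions, which by taking convex combinations can be made quasicentral. The conditions \eqref{Small} are countably many, and the $\ep$-test applies to the indicator functions of their failure. Consequently, given $y\in I_k$ and a separable subset of $A^\omega$, there is a positive contraction $g\in I_k$ which commutes with that subset and satisfies $gy=y$.

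We show that $e\in I_1+\dots+I_r$. After cutting down a representative by small constants, we may represent $e$ by positive $e_n$ with $\delta_n=\sup_\tau d_\tau(e_n)\to0$ along $\omega$. There is $c>0$ such that $\sum_kd_\tau((b_{k,n}-1/4)_+)\geq c$ for all $\tau\in T(A)$ and $\omega$-almost all $n$. Choose integers $L_n\to\infty$ along $\omega$ with $(L_n+1)\delta_n<c$ for $\omega$-almost all $n$. Almost divisibility gives $a_{k,n}\in(A\otimes\K)_+$ with
\[
L_n[a_{k,n}]\leq[b_{k,n}],\qquad[(b_{k,n}-1/4)_+]\leq(L_n+1)[a_{k,n}].
\]
Then $d_\tau(e_n)<\sum_kd_\tau(a_{k,n})$ for all $\tau$, so $e_n\precsim\bigoplus_ka_{k,n}$. Hence there are $y_{k,n}\in A_+$ with $y_{k,n}\precsim a_{k,n}$ and $\|e_n-\sum_ky_{k,n}\|<1/n$. These sequences are bounded, and they define $y_k\in I_k$ with $\sum_ky_k=e$.

Choose successively positive contractions $g_k\in I_k$ with $g_ky_k=y_k$ which commute with $Y$, with $e$, and with $g_1,\dots,g_{k-1}$. Then $\prod_k(1-g_k)$ annihilates each $y_k$, and therefore $e$. So the commuting positive elements
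\[
\chi_k=eg_k\prod_{l<k}(1-g_l)\in I_k\cap Y'
\]
have sum $e$.

Represent $\chi_k$ by positive elements $\chi_{k,n}$ satisfying \eqref{Small} with $L=m+1$. If $b_{k,n}=0$, then $\chi_{k,n}=0$. Otherwise $m\,d_\tau(\chi_{k,n})<d_\tau(b_{k,n})$ for all $\tau$, by simplicity. In either case there is a row $t_n\in M_{1,m}(A)$ with $\|t_n^*b_{k,n}t_n-\chi_{k,n}\otimes1_m\|<1/n$. Let $f(s)=(1-1/(2s))_+^{1/2}$, with $f(0)=0$, and put $Z_n=f(u_{k,n})t_n$. Then
\[
Z_n^*u_{k,n}Z_n=t_n^*b_{k,n}t_n,\qquad Z_n^*Z_n\leq2t_n^*b_{k,n}t_n.
\]
Thus $(Z_n)_n$ is bounded, and its entries define the elements $z_{i,k}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropExcision}]
Let $F\subset Y$ be a finite set containing $1$, and let $m\in\N$ and $0<\ep<1/2$. Take $h$ as in Lemma \ref{LemFree} for $q(F)$ and $\ep$. Choose a partition of unity $p_1,\dots,p_r$ by projections of $D$, and characters $\xi_k$ of $D$, such that the states $\varphi_k=\xi_k\circ\E_S\circ q$ satisfy
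\[
\Bigl\|\E_S(q(y))-\sum_k\varphi_k(y)p_k\Bigr\|<\ep,\quad y\in F.
\]
Then in $M_r(M)$ we have
\[
\bigl\|[p_kh\,q(y)\,hp_l]_{k,l}-\diag(\varphi_k(y)h^2p_k)\bigr\|<2\ep,\quad y\in F.
\]

Lift $hp_k$ to a positive contraction $h_k\in A^\omega$, and put $Y_1=C^*(Y,h_1,\dots,h_r)$. Take a positive contraction $e'\in J\cap Y_1'$ which is a unit for $J\cap Y_1$. For any matrix $Z$ over $Y_1$ we have $\|(1-e')Z\|\leq\|q(Z)\|$. So $w_k=(1-e')^{1/2}h_k$ and $u_k=w_k^*w_k$ satisfy
\[
\bigl\|[w_k^*yw_l]_{k,l}-\diag(\varphi_k(y)u_k)\bigr\|<2\ep,\quad y\in F.
\]
Since $\sum_k(q(u_k)-3/4)_+=(h^2-3/4)_+$, Lemma \ref{LemSplit} applies. Put $v_i=\sum_kw_kz_{i,k}$ for $i\leq m$. As $\sum_kz_{i,k}^*z_{i,k}\leq2e\leq2$, we obtain
\begin{equation}\label{ApproxExc}
\Bigl\|v_i^*yv_j-\delta_{i,j}\sum_k\varphi_k(y)\chi_k\Bigr\|\leq4\ep,\quad y\in F.
\end{equation}
In particular $\|v_i\|\leq2$.

By the Choi--Effros theorem there is a u.c.p.\ map $\lambda:D\to Y$ with $q\circ\lambda=\id$. Note that $\varphi_k(\lambda(\E_S(q(y))))=\varphi_k(y)$. Recall also that the $\chi_k$ commute with $Y$ and with each other, and add up to $e$. So \eqref{ApproxExc} shows that any finite number of the conditions
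\begin{gather*}
v_1^*v_1=e,\qquad v_i^*yv_j=\delta_{i,j}v_1^*\lambda(\E_S(q(y)))v_1,\\
[v_1^*\lambda(d)v_1,y]=0,\qquad[v_1^*\lambda(d)v_1,v_1^*\lambda(d')v_1]=0,
\end{gather*}
where $y\in Y$ and $d,d'\in D$, can be met approximately. By separability and the $\ep$-test they can all be met exactly. Put $\chi(d)=v_1^*\lambda(d)v_1$. Since $v_i^*v_i=e$, the $v_i$ and the range of $\chi$ lie in $J$.
\end{proof}

\section{Proof of (ii)$\Rightarrow$(i) of Theorem \ref{ThmMain}}\label{Sec4}

We keep the notation of Section \ref{Sec3}. Lifts of the $s_i$ to $A^\omega$ satisfy the right norm estimates only outside a small central element $e$. We cut the lifts down by $1-e$, and restore the missing variance with the elements $v_i$ of Proposition \ref{PropExcision}.

\begin{proof}[Proof of (ii)$\Rightarrow$(i) of Theorem \ref{ThmMain}]
Choose separable C$^*$-algebras $A\subset\tilde E\subset\tilde S\subset A^\omega$ with $q(\tilde E)=E$ and $q(\tilde S)=S$. Choose self-adjoint $x_i\in\tilde S$ with $q(x_i)=s_i$, and a u.c.p.\ map $\lambda:D\to\tilde E$ with $q\circ\lambda=\id$. Let $e\in J\cap\tilde S'$ be a positive contraction which is a unit for $J\cap\tilde S$. Apply Proposition \ref{PropExcision} to $Y=C^*(\tilde S,e)$ to obtain $v_i$ and $\chi$. Since $q(e)=0$, we have $v_i^*ev_i=0$, and so $ev_i=0$. Since $\chi(1)=e$, also $\chi(D)v_i=0$.

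The algebra $R=C^*(1,e,\chi(D))$ is commutative and commutes with $\tilde S$, and $q$ restricts to a character on it. Put $\hat E=R\otimes\tilde E$. Define completely positive maps $\eta_1,\eta_2:\hat E\to\hat E$ by
\[
\eta_1(c\otimes y)=(1-e)c\otimes\lambda(\E(q(y))),\qquad
\eta_2(c\otimes y)=q(c)\chi(\E(q(y)))\otimes1.
\]
Then $\eta=\eta_1+\eta_2$ is unital. We identify $A$ with $1\otimes A\subset\hat E$. It suffices to show that there is a homomorphism $S(\hat E,\eta)\to A^\omega$ which sends $c\otimes y$ to $cy$ and the $i$-th semicircular generator to
\[
x_i'=(1-e)^{1/2}x_i+v_i+v_i^*.
\]

We first describe a general construction. Let $\pi$ be a unital representation of $\hat E$ on a Hilbert space $\cG$. Let $\cF$ be the Fock module of $(E,\E)$, and let $\cF\otimes\cG$ be the Hilbert space obtained from the semi-inner product
\[
\langle\zeta\otimes\xi,\zeta'\otimes\xi'\rangle
=\bigl\langle\xi,\pi\bigl(\chi(\E(\langle\zeta,\zeta'\rangle))\otimes1\bigr)\xi'\bigr\rangle.
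\]
Let $\cK(\cG)$ be the direct sum of countably many copies of $\cF\otimes\cG$. The algebra $\cT(E,\E)$ acts on it from the left, and we let $\hat E$ act through $\kappa:\hat E\to E$, $\kappa(c\otimes y)=q(c)q(y)$. Define $V_j:\cG\to\cK(\cG)$ by sending $\xi$ to $\Omega\otimes\xi$ in the $j$-th copy. For $w\in\hat E$ we have
\begin{equation}\label{Tail}
V_i^*\kappa(w)V_j=\delta_{i,j}\pi(\eta_2(w)),\qquad
\ell_i^*\kappa(w)V_j=0,\qquad
\ell_i^*\kappa(w)\ell_j=\delta_{i,j}\kappa(\eta(w)).
\end{equation}
Suppose in addition that there are operators $k_i$ on $\cG$ with
\begin{equation}\label{Interior}
k_i^*\pi(w)k_j=\delta_{i,j}\pi(\eta_1(w)),\quad w\in\hat E.
\end{equation}
By \eqref{Tail} and \eqref{Interior}, the operators
\begin{equation}\label{BigL}
L_i=\begin{pmatrix}k_i&0\\ V_i&\ell_i\end{pmatrix}\quad\text{on }\cG\oplus\cK(\cG)
\end{equation}
satisfy the relations \eqref{Toeplitz} for $\eta$ and the representation $\pi\oplus\kappa$. So they define a representation of $\cT(\hat E,\eta)$.

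Now represent $A^\omega$ faithfully and unitally on a Hilbert space $\cH$, and let $\hat E$ act by $c\otimes y\mapsto cy$. Let $\cK$ be the closed span of the vectors $yv_j\xi$, where $y\in\tilde S$, $j\in\N$ and $\xi\in\cH$. Put $\cG=\cH\ominus\cK$. Both subspaces are invariant under $\tilde S$ and $R$, and $R$ acts on $\cK$ by the character $q$. In particular $e$ vanishes on $\cK$, and so does each $v_j$, because $v_j^*v_j=e$. By Proposition \ref{PropExcision} and the density of $S\Omega$ in $\cF$, the formula
\[
yv_j\xi\mapsto q(y)V_j\xi,\quad y\in\tilde S,\ \xi\in\cG,
\]
defines a unitary from $\cK$ onto $\cK(\cG)$. Under this identification $\cH=\cG\oplus\cK(\cG)$, the element $v_j$ is $V_j$, and $y\in\tilde S$ acts on $\cK(\cG)$ as $q(y)$.

The operators $k_i$ need not exist on $\cG$, so we enlarge it. Write $\cG=\cG_0\oplus\cG_1$ with $\cG_1=\ker(1-e)$. As $(J\cap\tilde S)(1-e)=0$, the action of $\tilde S$ on $\cG_0$ factors through $S$. Since $R$ is commutative, we obtain a representation of $R\otimes S$ on $\cG_0$. Now $R\otimes S$ is a unital subalgebra of $R\otimes\cT(E,\E)$. Hence there is a unital representation $\rho$ of the latter on a space $\cG_0'\supset\cG_0$ such that $\cG_0$ reduces $\rho(R\otimes S)$ and carries the given representation. Put $\cG'=\cG_0'\oplus\cG_1$. Let $\hat E$ act on $\cG_0'$ by $\rho\circ(\id\otimes q)$ and on $\cG_1$ as before. The operators
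\[
k_i=\rho\bigl((1-e)^{1/2}\otimes\ell_i\bigr)\oplus0
\]
satisfy \eqref{Interior} on $\cG'$; on $\cG_1$ both sides are zero. Thus \eqref{BigL} gives a representation of $\cT(\hat E,\eta)$ on $\cG'\oplus\cK(\cG')$.

The subspace $\cG\subset\cG'$ reduces $\hat E$ and the operators $k_i+k_i^*$, and on it $k_i+k_i^*=(1-e)^{1/2}x_i$. It follows that $\cK(\cG')=\cK(\cG)\oplus\cK(\cG'\ominus\cG)$, and that $\cH=\cG\oplus\cK(\cG)$ reduces $\hat E$ and the operators $L_i+L_i^*$. On $\cK(\cG)$ we have $\ell_i+\ell_i^*=x_i=(1-e)^{1/2}x_i$. Therefore $L_i+L_i^*$ restricts to $x_i'$ on $\cH$. The restriction of our representation of $S(\hat E,\eta)$ to $\cH$ takes its values in $A^\omega$, and it is the desired homomorphism.
\end{proof}

\begin{remark}
The covariance constructed above factors through the commutative algebra $R\otimes D$. In particular it is a nuclear map, whether or not $A$ is exact. Moreover, $\tilde E$ can be chosen to contain any given separable subset of $A^\omega$.
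\end{remark}

\section{Proof of (i)$\Rightarrow$(iii)$\Rightarrow$(ii) of Theorem \ref{ThmMain}}\label{Sec5}

In this section $A$ is unital, simple and infinite-dimensional, and $B$ is exact. Replacing $B$ by $B\otimes\K$, we assume that $B$ is stable. We put $C=A\otimes B$. The word trace now means a lower semicontinuous $[0,\infty]$-valued trace on $C$.

\begin{lemma}\label{LemLocal}
Let $a,b\in C_+$, with $a$ in the closed ideal generated by $b$, and let $\ep>0$. There are $c\in B_+$, $a'\in(A\otimes\overline{cBc})_+$ and $x_1,\dots,x_K\in C$ such that
\[
a'\precsim a,\qquad(a-2\ep)_+\precsim(a'-\ep)_+,\qquad1\otimes c=\sum_{j=1}^Kx_j^*bx_j.
\]
\end{lemma}
\begin{proof}
Since $A$ is simple and $B$ is exact, the ideal generated by $b$ is $A\otimes I$ for an ideal $I$ of $B$ \cite[Corollary 9.4.6]{BO}. Take $c=(c'-\delta)_+$, where $c'$ is far out in an approximate unit of $I$ and $\delta>0$ is small, so that $a'=(1\otimes c)a(1\otimes c)$ is within $\ep$ of $a$. The element $1\otimes c$ is a cut-down of a positive element of the ideal generated by $b$, and so it has the stated form.
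\end{proof}

The next proof uses semicircular elements to turn Cuntz--Pedersen comparison into Cuntz comparison. This idea goes back to U. Haagerup \cite{Haa}; see also \cite{GR}.

\begin{proposition}\label{PropComp}
If $A$ is locally selfless, then $C$ has strict comparison by traces.
\end{proposition}
\begin{proof}
Let $\theta:S(E,\eta)\to A^\omega$ extend the diagonal embedding. Since $B$ is exact, the natural map $A^\omega\otimes B\to C^\omega$ is continuous for the minimal norm. So $\theta$ induces a homomorphism $S(E,\eta)\otimes B\to C^\omega$ extending the diagonal embedding of $C$. Suppose that $d_\tau(a)\leq\gamma d_\tau(b)$ for all traces $\tau$, where $a,b\in C_+$ and $0<\gamma<1$. It is enough to show that $(a-\ep)_+\precsim b$ in $S(E,\eta)\otimes B$ for every $\ep>0$.

The trace which is $0$ on the ideal generated by $b$ and $\infty$ elsewhere shows that $a$ belongs to this ideal. By Lemma \ref{LemLocal} we may assume that $a\in A\otimes\overline{cBc}$ and $1\otimes c=\sum_jx_j^*bx_j$. Choose $\delta>0$ with
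\begin{equation}\label{Gap}
\sqrt{1-2\delta}>\sqrt{\gamma+\delta}+\delta.
\end{equation}
Let $f:[0,\infty)\to[0,1]$ be continuous, with $f(0)=0$ and $f=1$ on $[\ep,\infty)$. Choose non-negative $g_n\in C_0((0,\|b\|])$ with $\sum_ng_n=1$ pointwise and $\|g_n\|\to0$. Then $b'=\gamma\bigoplus_ng_n(b)\in C\otimes\K$ satisfies $\tau(f(a))\leq\gamma d_\tau(b)=\tau(b')$ for all traces.

By a theorem of Robert \cite[Theorem 1]{Rob09}, this inequality implies that there are finitely many $Y_i\in C\otimes\K$ with
\[
\Bigl\|f(a)\otimes e_{1,1}-\sum_iY_i^*Y_i\Bigr\|<\delta,\qquad\sum_iY_iY_i^*\leq b'.
\]
Taking sufficiently many entries from the first columns of the $Y_i$, we get finitely many $y_i\in\overline{bC}$ with $\|f(a)-\sum_iy_i^*y_i\|<\delta$ and $\sum_iy_iy_i^*\leq\gamma$. After multiplying them on the right by a suitable contraction \cite[Lemma 2.2]{KR02}, we may assume that $\sum_iy_i^*y_i=a_0^2$, where $a_0=(f(a)-\delta)_+^{1/2}$. Add to this family the elements $\nu^{1/2}b^{1/2}x_j$, with $\nu>0$ small. We then have
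\[
y_i\in\overline{bC},\qquad\sum_iy_i^*y_i=a_0^2+\nu(1\otimes c),\qquad\sum_iy_iy_i^*\leq\gamma+\delta.
\]

We work in $\cT(E,\eta)\otimes\tilde B$, where $\tilde B$ is the unitization, and write $\eta$ for $\eta\otimes\id$. For $\beta>0$ put
\[
h=\eta\Bigl(\sum_iy_i^*y_i\Bigr)=\eta(a_0^2)+\nu(1\otimes c),\qquad g=(h+\beta)^{-1/2}.
\]
Since $h\geq\nu(1\otimes c)$, we have $ghg\geq1-1\otimes\beta(\nu c+\beta)^{-1}$. The right side is fixed by $\eta$. As $a_0\in A\otimes\overline{cBc}$, we can choose $\beta$ so small that $a_0\eta(ghg)a_0\geq a_0^2-\delta$.

Let $N\in\N$. Take distinct semicircular generators $s_{i,k}=\ell_{i,k}+\ell_{i,k}^*$ and $s_k'=\ell_k'+\ell_k'^*$, for $1\leq k\leq N$, and set
\[
z=N^{-1/2}\sum_{i,k}y_is_{i,k}\,g\,s_k'a_0\in\overline{b(S(E,\eta)\otimes B)}.
\]
Since $\ell_{i,k}^*g\ell_k'=0$, we have $z=z_++z_-+z_0$. Here $z_+$, $z_-$ and $z_0$ are obtained by replacing $s_{i,k}gs_k'$ with $\ell_{i,k}g\ell_k'$, $\ell_{i,k}^*g\ell_k'^*$ and $\ell_{i,k}g\ell_k'^*$, respectively. By \eqref{Toeplitz},
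\[
z_+^*z_+=a_0\eta(ghg)a_0\geq a_0^2-\delta,\qquad
z_-z_-^*=\sum_iy_i\eta\bigl(g\eta(a_0^2)g\bigr)y_i^*\leq\gamma+\delta.
\]
The rows $(\sum_iy_i\ell_{i,k})_k$ and $(a_0\ell_k')_k$ have norm at most $\|h\|^{1/2}$ and $1$. So $\|z_0\|\leq N^{-1/2}\|h\|^{1/2}\|g\|$, which is less than $\delta$ for large $N$.

Put $a_1=(a-\ep)_+$, so that $a_0^2a_1=(1-\delta)a_1$. In any representation, every vector $\xi$ in the range of $a_1$ satisfies
\[
\|z\xi\|\geq\bigl(\sqrt{1-2\delta}-\sqrt{\gamma+\delta}-\delta\bigr)\|\xi\|.
\]
By \eqref{Gap}, $a_1^2$ is dominated by a multiple of $a_1z^*za_1$. Hence $a_1\precsim z^*z\precsim zz^*\precsim b$.
\end{proof}

The following is a version with coefficients of Thiel's theorem \cite{Thi}, which is the case $B=\K$. As in his work, the point is that traces of positive elements can be approximated by ranks.

\begin{proposition}\label{PropDiv}
If $C$ has strict comparison by traces, then $C$ is pure.
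\end{proposition}
\begin{proof}
Almost unperforation is immediate. Let $a\in C_+$, $\ep>0$ and $k\in\N$. Apply Lemma \ref{LemLocal} with $b=a$, so that $d_\tau(1\otimes c)\leq Kd_\tau(a)$ for all traces $\tau$. With $f$ as in the preceding proof,
\[
d_\tau((a-2\ep)_+)\leq\tau(f(a'))\leq d_\tau(a).
\]
Given $n\in\N$, choose a non-zero $u\in A_+$ with $n[u]\leq[1]$, and finitely many $w_j\in\overline{Au}$ with $\sum_jw_jw_j^*=1$. The element
\[
h=\sum_j(w_j^*\otimes1)f(a')(w_j\otimes1)
\]
satisfies $\tau(h)=\tau(f(a'))$. It lies in the hereditary subalgebra generated by $u\otimes c$, so $d_\tau(h)\leq(K/n)d_\tau(a)$.

Put $t=k+1/2$ and $z=\bigoplus_{l\geq0}(h-lt)_+$, which is a finite sum. We have $\tau(h)=\int_0^\infty d_\tau((h-s)_+)\,ds$, and the integrand is decreasing. Therefore
\[
\tau(h)/t\leq d_\tau(z)\leq\tau(h)/t+d_\tau(h).
\]
It follows that, for all traces $\tau$,
\[
d_\tau((a-2\ep)_+)\leq t\,d_\tau(z),\qquad
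k\,d_\tau(z)\leq\Bigl(\frac kt+\frac{kK}n\Bigr)d_\tau(a).
\]
For large $n$ the last constant is less than $1$, and $t<k+1$. Strict comparison by traces gives $k[z]\leq[a]$ and $[(a-2\ep)_+]\leq(k+1)[z]$.
\end{proof}

\begin{proof}[Proof of (i)$\Rightarrow$(iii)$\Rightarrow$(ii) of Theorem \ref{ThmMain}]
The first implication is the combination of Propositions \ref{PropComp} and \ref{PropDiv}. For the second, take $B=\C$ in (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorPure}]
Pureness forces $A$ to be infinite-dimensional. If $T(A)\neq\emptyset$, then almost unperforation and the assumption on quasitraces give strict comparison \cite{Ror}, and Theorem \ref{ThmMain} applies. By \cite{Haa} the assumption on quasitraces holds when $A$ is exact.

If $T(A)=\emptyset$, then $A$ has no normalized quasitrace, and almost unperforation implies that it is purely infinite. Let $\varphi$ be a pure state of $A$. Excision of $\varphi$ \cite{AAP}, pure infiniteness and the $\ep$-test give $v_1,v_2,\dots\in A^\omega$ with $v_i^*av_j=\delta_{i,j}\varphi(a)$ for $a\in A$ (cf.\ \cite{Oza}). So $A$ is locally selfless, with $E=A$ and $\eta=\varphi(\cdot)1$. Propositions \ref{PropComp} and \ref{PropDiv} do not require a tracial state, and they complete the proof.
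\end{proof}

\end{document}
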